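\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\allowdisplaybreaks
\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

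\title[Traces and local statistics to all orders]
{Traces determine the local statistics of\\ Wigner matrices to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the local eigenvalue statistics of a real or complex Wigner
matrix $X$ are determined, to every order in $1/N$, by the joint law of
finitely many traces. Given $D$ there is a $K$ such that any fixed number of
eigenvalues of $X$ are distributed, up to an error $N^{-D}$, like those of a
Gaussian matrix conditioned to share the traces of $X,\dots,X^K$. This holds
throughout the spectrum and on every polynomial scale, and the entries may be
discrete. We also expand the distribution of the eigenvalue gaps to all
orders in terms of the finite $N$ higher order free cumulants.
\end{abstract}

\maketitle

\section{Introduction}

The semi-circle law sees only the variance of the entries of a Wigner matrix
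$X$, but the fluctuations of the traces $\Tr(X^m)$ see much more. Khorunzhy,
Khoruzhenko, and Pastur \cite{KKP} found the fourth cumulant of the entries in
their covariance, which was later described by annular pairings in
\cite{MMPS}. Mingo and Munoz George \cite{MM1} computed the third cumulants of
the traces using the higher order free cumulants of \cite{CMSS}, and there the
sixth cumulant of the entries appears. In \cite{MM2} they treated all orders,
for rotation invariant entries and a Gaussian diagonal.

The local statistics of the eigenvalues behave in the opposite way. Their
limits are those of the Gaussian ensembles, both at the edge \cite{So} and in
the bulk \cite{EPRSY,TV,ESY,EY,BEYY,BH}. At finite $N$ they do depend on the
entries. For example, the fourth cumulant moves a bulk eigenvalue by an amount
comparable to the eigenvalue spacing \cite{LS}. In this paper we shall show
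that all of this dependence, at every order in $1/N$, passes through the
traces whose cumulants are studied in the papers above.

Let us describe the comparison we make. We write $X=W/\sqrt N$, where the
entries of $W$ have moments of all orders (Definition \ref{def:wigner}). We
let $\lambda_1(W)\geq\dots\geq\lambda_N(W)$ be the eigenvalues of $X$, and
$\lambda_I=(\lambda_i)_{i\in I}$. Let $G$ be the Gaussian matrix, GOE or GUE,
of the same symmetry class as $W$. For $K\geq1$ we define a random matrix
$G^{[K]}$ by first sampling $W$, and then sampling $G$ conditioned on
\[
\Big|\sum_i\lambda_i(G)^j-\sum_i\lambda_i(W)^j\Big|\leq N^{-K},
\qquad j=1,\dots,K.
\]
The law of $G^{[K]}$ depends on $W$ only through the joint law of
$\Tr(X),\dots,\Tr(X^K)$.

\begin{theorem}[Main theorem]\label{thm:main}
For every $D>0$ there is a $K=K(D)$ with the following property. For every
real or complex Wigner matrix $W$, all $k,A\geq1$, and all large $N$,
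\[
\big|\E\,(\varphi 1_B)(\lambda_I(W))
-\E\,(\varphi1_B)(\lambda_I(G^{[K]}))\big|\leq N^{-D}
\]
for all sets $I$ of $k$ indices, all convex sets $B\subseteq\bR^k$, and all
$\varphi:\bR^k\to[0,1]$ with Lipschitz constant at most $N^A$.
\end{theorem}

Note that $K$ does not depend on $k$, on $A$, or on the law of the entries.
The indices may lie anywhere in the spectrum and there is no averaging over
the energy. No smoothness is assumed, so the theorem applies to symmetric
matrices of random signs. The number $k$ of eigenvalues is fixed, and we have
not tried to make $K(D)$ small.

The first consequence is that finitely many polynomial traces determine the
higher order fluctuations of all linear statistics, however rough. This
includes counting functions, and $\Tr(e^{itX})$ for $t$ up to any power of
$N$. We write $k_r$ for the $r^{th}$ classical cumulant.

\begin{corollary}\label{cor:linear}
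Let $K=K(D+r+1)$. Suppose that each of $f_1,\dots,f_r$ is the indicator of an
interval, or is bounded by $1$ and $N^A$-Lipschitz. Then
$k_r(\Tr f_1(X),\dots,\Tr f_r(X))$ changes by $O(N^{-D})$ when $W$ is replaced
by $G^{[K]}$.
\end{corollary}

The second extends the four moment theorem of Tao and Vu \cite{TV} to any
number of moments, with no loss for sharp cutoffs.

\begin{corollary}\label{cor:matching}
If the entries of two Wigner matrices have the same mixed moments up to order
$n\geq4$, then their probabilities for the event $\{\lambda_I\in B\}$, with
$B$ convex, differ by $O(N^{(3-n)/2+\eps})$ for every $\eps>0$.
\end{corollary}

For gaps we can write the dependence on the traces as an explicit series. Let
$\beta=1$ in the real case and $\beta=2$ in the complex case, and put
$\langle A,B\rangle=\frac\beta2\Tr(AB)$. For an integer partition $\mu$, of
size $|\mu|$ and with $\ell(\mu)$ parts, let
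$t_\mu(A)=\prod_iN^{-\mu_i/2}\Tr(A^{\mu_i})$. Let $U$ be an independent Haar
orthogonal or unitary matrix. We define $m_\mu$ and $c_\mu$, for
$|\mu|\leq N$, by the formal series
\begin{equation}\label{eq:M}
M(A)=e^{-\langle A,A\rangle/2}\,\E\, e^{\langle A,UWU^*\rangle}
=\sum_\mu m_\mu t_\mu(A)=\exp\Big(\sum_\mu c_\mu t_\mu(A)\Big).
\end{equation}
When $\beta=2$ and $\mu$ has $j_k$ parts equal to $k$, the number
$N^{\ell(\mu)-2}c_\mu\prod_kj_k!\,k^{j_k}$ is the finite $N$ form of the free
cumulant $\kappa_\mu$ of \cite{CMSS}, with $1$ subtracted from $\kappa_2$. So
\cite{MM1} concerns the leading term of $c_\mu$ when $\mu$ has three parts. We
write $\wick f(W)=\E_Gf(W+iG)$ for the Wick ordering of a polynomial $f$.

\begin{theorem}\label{thm:gaps}
Fix $k$ and $D$. Let $\cE$ be the event that
$\lambda_a-\lambda_{a+1}\in B_a$ for all $a\in I$, where $|I|=k$ and the $B_a$
are intervals. Then, uniformly in $\cE$,
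\[
\Prob(W\in\cE)=\sum_{d\leq30D}g_d+O(N^{-D}),\qquad
g_d=\sum_{|\mu|=d}m_\mu\,\E\big(1_\cE(G)\,\wick{t_\mu}(G)\big).
\]
Here $g_0=\Prob(G\in\cE)$ and $g_d=O(N^{-d/30})$.
\end{theorem}

Asymptotic expansions of local statistics are available for invariant
ensembles, see \cite{Bor,LMZ}. For Wigner matrices the closest results in the
literature give a fixed rate. Bourgade \cite{Bou} obtained quantitative
universality, and treated very small gaps when the entries are smooth.
Schnelli and Xu \cite{SX} obtained the rate $N^{-1/3+\eps}$ at the edge. Zhang
\cite{Z} obtained the rate $N^{-1/2+\eps}$ for a bulk gap, when the entries
take sufficiently many values, by matching many moments. That comparison stops
at the scale $N^{-3/2}$, which is the effect of one entry on one eigenvalue.
Theorem \ref{thm:main} requires us to go below this scale by an arbitrary
power of $N$.

As in \cite{EPRSY,ESY}, we first treat matrices with a Gaussian component and
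then remove it, but both steps are done differently. For the first step we
bound the cumulants $c_\mu$ up to degree $N^\kappa$. Together with rigidity,
this shows that the eigenvalue density relative to the Gaussian one is
essentially a function of $K$ traces. For the second step we extrapolate in
the size of the Gaussian component, in the spirit of the reverse heat flow of
\cite{EPRSY}. This handles low frequencies. We remove the high frequencies by
resampling a sparse set of entries and taking repeated differences. The order
and the sparsity are chosen so that no arithmetic information about the
eigenvectors is needed.

Several of the tools come from other settings. Differencing of characteristic
functions is used in \cite{Go,SS}, and decoupling was applied to symmetric
matrices in \cite{CTV}. The use of a semigroup at complex times to approximate
by polynomials is dual to an estimate of Meyer, see \cite{MN}. Expansions of
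invariant likelihood ratios in finite $N$ cumulants appear in \cite{KMW}.

The sections are arranged as follows. Section \ref{sec:model} fixes the model
and recalls the local law. In Section \ref{sec:cumulants} we study polynomials
in traces and bound the cumulants. Section \ref{sec:divisible} treats matrices
with a Gaussian component, and Section \ref{sec:conditioned} treats the
conditioned Gaussian ensemble. In Section \ref{sec:removing} we remove the
Gaussian component. The main theorem is proved in Section \ref{sec:main}, and
Theorem \ref{thm:gaps} in Section \ref{sec:gaps}.

\section{Wigner ensemble and the local law}\label{sec:model}

Let $\cH$ be the space of real symmetric ($\beta=1$) or complex Hermitian
($\beta=2$) matrices of size $N$, with the norm $|A|^2=\langle A,A\rangle$.

\begin{definition}\label{def:wigner}
A \textit{Wigner matrix} is a random element $W=(x_{ij})$ of $\cH$ such that
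\begin{itemize}
\item[$\diamond$] the $x_{ij}$ with $i\leq j$ are independent and centred;
\item[$\diamond$] the $x_{ij}$ with $i<j$ have a common law, with
$\E|x_{12}|^2=1$, and with $\E(x_{12}^2)=0$ if $\beta=2$;
\item[$\diamond$] the $x_{ii}$ have a common law, with variance
$\sigma^2\geq0$;
\item[$\diamond$] for each $p$, $\E|x_{ij}|^p$ is bounded independently of $N$.
\end{itemize}
The laws may depend on $N$. We put $k_4=\E|x_{12}|^4-1-2/\beta$.
\end{definition}

\begin{notation}
All estimates are for large $N$, and are uniform over Wigner matrices with
given moment bounds. We write $O(N^{-\infty})$ for a quantity which is
$O(N^{-D})$ for every $D$. An event holds \textit{with overwhelming
probability} if its complement has probability $O(N^{-\infty})$.

The matrix $G$ is the standard Gaussian vector of $\cH$. We denote its law by
$\gamma$ and the norm of $L^p(\gamma)$ by $\|\cdot\|_p$. Its ordered
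eigenvalues have the density
\[
p_N(\lambda)=Z_N^{-1}\prod_{i<j}(\lambda_i-\lambda_j)^\beta\,
e^{-\beta N\sum_i\lambda_i^2/4}.
\]
A function on $\cH$ is \textit{invariant} if it depends only on the
eigenvalues.

Let $\rho_{sc}$ be the semi-circle density, $m_{sc}$ its Stieltjes transform,
and $\bar\lambda_1>\dots>\bar\lambda_N$ its $N$-quantiles. We put
$R(z)=(X-z)^{-1}$ and $\zeta_j=\Tr(X^j)-N\int x^j\rho_{sc}$. We also put
\[
\Psi(y)=\big((2-|y|)_++N^{-2/3}\big)^{1/2},\qquad
\Delta(y)=\frac1{N\Psi(y)}.
\]
Thus $\Delta(y)$ is the eigenvalue spacing near $y$, and
$N^{-1/3}\leq\Psi\leq2$. We write $\|\cdot\|$ for the operator norm and
$\|\cdot\|_{\max}$ for the largest modulus of an entry.
\end{notation}

\begin{theorem}[\cite{EYY}, {\cite[Theorems 2.3 and 7.6]{EKYY}}]
\label{thm:local}
Let $0<\eps<1/10$. With overwhelming probability,
\begin{enumerate}
\item $|\lambda_i-\bar\lambda_i|\leq N^\eps\Delta(\bar\lambda_i)$ for all $i$;
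hence $\|X\|\leq5/2$ and $\sqrt N\,|\lambda-\bar\lambda|\leq CN^{\eps}$;
\item $\|R(z)-m_{sc}(z)1\|_{\max}\leq\Psi(y)$ whenever
$z=y+iN^\eps\Delta(y)$ and $|y|\leq2+N^{-2/3+\eps}$.
\end{enumerate}
\end{theorem}

Part $(ii)$ follows from the usual error term
$(\mathrm{Im}\,m_{sc}/N\eta)^{1/2}+1/(N\eta)$, where $\eta=\mathrm{Im}\,z$,
because $\mathrm{Im}\,m_{sc}(z)\leq CN^{\eps/2}\Psi(y)$. The normalization of
\cite{EKYY} differs from ours by a harmless factor $1+O(1/N)$.

\begin{lemma}\label{lemma:gaussian}
The following hold under $\gamma$.
\begin{enumerate}
\item The law of $\lambda_I$, restricted to the event $\|X\|\leq3$, has a
density bounded by $CN^{2|I|}$.
\item For fixed $a>0$ and $l\geq1$, the probability that there are $2l$
eigenvalues within $N^{-a}\Delta(y)$ of $y$ is $O(N^{-al})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $i\in I$ add a number $h_i\in[0,N^{-2}]$ to
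$\lambda_1,\dots,\lambda_i$. No difference $\lambda_j-\lambda_{j+1}$
decreases, so on $\|X\|\leq3$ the density $p_N$ loses at most a constant
factor. The map from $h$ to the new $\lambda_I$ preserves volume, and
averaging over $h$ gives $(i)$.

The GUE is determinantal and its one point function is at most $C/\Delta(y)$,
see \cite{LL}. By Hadamard's inequality it has $l$ eigenvalues in the given
interval with probability $O(N^{-al})$. The GUE spectrum is distributed as
every second point of the union of two independent GOE spectra, of sizes $N$
and $N+1$ \cite{FR}. This gives $(ii)$ in the real case as well.
\end{proof}

\section{Polynomials in traces and free cumulants at finite $N$}
\label{sec:cumulants}

\begin{notation}
Let $\kappa>0$ be small and $J=\lfloor N^\kappa\rfloor$. Let $\cP$ be the
space of invariant polynomials of degree at most $J$. Products in $\cP$ are
truncated at degree $J$. The $t_\mu$ form a basis of $\cP$. We define a norm
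by declaring them orthogonal, with
\[
\|t_\mu\|_*^2=\prod_kj_k!\,(2k/\beta)^{j_k},
\]
where $j_k$ is the number of parts equal to $k$. Multiplication by $t_k$ and
the derivative $\partial/\partial t_k$ both have norm at most $\sqrt{2J}$.
Recall that for any polynomial $f$,
\begin{equation}\label{eq:wick}
\E\,\wick f(A+G)=f(A),\qquad
\gamma\big(\wick f\,e^{\langle A,\cdot\rangle}\big)=f(A)e^{|A|^2/2}.
\end{equation}
\end{notation}

\begin{lemma}\label{lemma:norm}
For $f\in\cP$ we have $\|\wick f\|_2\leq2\|f\|_*$.
\end{lemma}

\begin{proof}
We may assume that $f$ is homogeneous of degree $d$. Write
$f(A)=N^{-d/2}\sum_\pi a_\pi\Tr_\pi(A)$, where $\Tr_\pi$ contracts the $2d$
indices of $A^{\otimes d}$ along the pairing $\pi$. For $\beta=2$ we use only
pairings of row indices with column indices. We take $a_\pi$ to depend only on
the partition formed by the lengths of the resulting traces. Then
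\[
\|\wick f\|_2^2=d!\,(2/\beta)^d\sum_{\pi,\pi'}a_\pi\bar a_{\pi'}
N^{\#(\pi\vee\pi')-d}.
\]
There are $d!\,(2/\beta)^d/\|t_\mu\|_*^2$ pairings of type $\mu$, so the terms
with $\pi=\pi'$ add up to $\|f\|_*^2$. The row sums of the matrix
$(N^{\#(\pi\vee\pi')-d})$ are at most $\prod_{j<d}(1+2j/N)\leq2$, and so is
its norm.
\end{proof}

We shall use the genus expansion in the following form. Take $\ell$ traces of
words in $A$ and $G$, with a factor $N^{-1/2}$ for each letter. Wick's formula
pairs the letters $G$, with a possible twist in each pair when $\beta=1$. A
pairing with $j$ pairs which connects all the traces gives a connected surface
with $\ell$ vertices and $j$ edges. The faces that contain a letter $A$ give a
factor $t_\nu(A)$, and each of the $f_0$ other faces gives a factor $N$. The
Euler characteristic is at most $2$, so the contribution is
\begin{equation}\label{eq:genus}
N^{e}\,t_\nu(A)\qquad\text{with}\qquad e=f_0-j\leq2-\ell-\ell(\nu).
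\end{equation}

Wick ordering merges short traces into long ones. The next lemma shows that
the very long ones can be ignored.

\begin{lemma}\label{lemma:few}
Given $K_0$ and $D$ there is a $K$ such that the following holds for all small
enough $\kappa$. If $f\in\cP$ involves only $t_1,\dots,t_{K_0}$, then
$\wick f$ is within $N^{-D}\|f\|_*$ in $L^2(\gamma)$ of a polynomial in
$\zeta_1,\dots,\zeta_K$.
\end{lemma}

\begin{proof}
The function $y_k=\wick{t_k}$ is a polynomial in $\zeta_1,\dots,\zeta_k$.
Define a linear map $f\mapsto h_f$ by sending $e^{\theta\cdot t}$ to
$\exp(\theta\cdot y-\frac12\mathrm{Var}_\gamma(\theta\cdot y))$, as power
series in $\theta\in\bR^{K_0}$. Then $h_f$ is a polynomial in
$\zeta_1,\dots,\zeta_{K_0}$. By \eqref{eq:wick}, $h_f=\wick{\cU f}$ with
$\cU f(A)=\E\, h_f(A+G)$. We have
\[
\cU e^{\theta\cdot t}=e^{\theta\cdot t}
\exp\Big(\sum_{\ell\geq2}C_\ell/\ell!\Big),
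\]
where $C_\ell$ is the $\ell^{th}$ cumulant of $\theta\cdot y(A+G)$, with its
value at $A=0$ removed when $\ell=2$. It is a sum over connected pairings, and
by \eqref{eq:genus} each of its terms has $e\leq-\ell/3$.

Let $\cU_v$ be the operator obtained from the part of degree $v$ in $\theta$
of the last factor by replacing $\theta_k$ with $\partial/\partial t_k$, the
derivatives acting first. Then $\cU=1+\sum_{v\geq2}\cU_v$. A term of $\cU_v$
which does not vanish on $\cP$ has at most $\min(K_0v,J)$ letters. So there
are at most $K_0^v(2J)^{K_0v}$ such terms, and each has $v$ derivatives and at
most $K_0v$ multiplications. Hence
\[
\|\cU_vf\|_*\leq\big((2J)^{3K_0}N^{-1/3}\big)^v\|f\|_*\leq N^{-v/4}\|f\|_*.
\]
Moreover $\cU_vf$ involves only $t_1,\dots,t_{K_0v}$.

Let $V=\lceil4D\rceil+4$. By Lemma \ref{lemma:norm},
$\wick f=h_f+\wick{f'}+O(N^{-D-1}\|f\|_*)$, where $f'=-\sum_{v=2}^V\cU_vf$
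involves only $t_1,\dots,t_{K_0V}$ and $\|f'\|_*\leq2N^{-1/2}\|f\|_*$.
Repeating this $V$ times proves the lemma with $K=K_0V^V$.
\end{proof}

We turn to the cumulants. Define $c^0_\mu$ by
\begin{gather*}
\sum_\mu c_\mu^0t_\mu
=a_1\Big(t_1^2+\frac2\beta t_2\Big)+a_2\Big(t_2^2+\frac2\beta t_4\Big),\\
a_1=\frac{\beta^2}8\Big(\sigma^2-\frac2\beta\Big),\qquad
a_2=\frac{\beta^2}{16}k_4.
\end{gather*}
For $\beta=2$ the coefficient of $t_2^2$ corresponds to the value
$\kappa_{2,2}=2k_4$ of \cite{MMPS,MM1}.

\begin{theorem}\label{thm:cumulants}
Suppose that the entries of $W$ are bounded by $N^{1/200}$ and that $\kappa$
is small. Then $|c_\mu-c_\mu^0|\leq N^{-|\mu|/12}$ for all $|\mu|\leq J$.
\end{theorem}

\begin{proof}
Write $\log\E\, e^{\langle A,W\rangle}-|A|^2/2=\sum_{k\geq2}S_k(A)$, with
$S_k$ homogeneous of degree $k$. By independence $S_k$ is a sum over $i\leq j$
of polynomials in $A_{ij}$ and $A_{ji}$. Their coefficients are at most
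$(CN^{1/200})^k$, and are $O(1)$ for $k\leq4$. Also $S_2=a_1\sum_iA_{ii}^2$.

Fix $2\leq d\leq J$. Let $B$ be a complex $d\times d$ matrix, symmetric if
$\beta=1$, with entries of modulus at most $1$. We evaluate $S_k$ at
$A=\sqrt N\,U(B\oplus0)U^*$, so that $t_k(A)=\Tr(B^k)$. Since
$\|U_{ia}\|_{L^p}\leq C\sqrt{p/N}$, we have
$\|A_{ij}\|_{L^p}\leq Cd^2pN^{-1/2}$. We now bound $S_k$ in $L^d$ of Haar
measure.

For $k\geq5$ the triangle inequality gives $N^2(Cd^4N^{1/200-1/2})^k$.

For $k=3$ the diagonal terms give $Cd^CN^{-1/2}$. Multiplying the rows of $U$
by independent signs $\omega_i$ multiplies the $(i,j)$ term by
$\omega_i\omega_j$. So by Bonami's inequality the other terms give
$Cd^CN\cdot N^{-3/2}$.

For $k=2,4$, each of the $O(Nd)$ partial derivatives of $S_k$ in the entries
of $U$ has norm at most $Cd^CN^{-1/2}$. Only $d<N$ columns occur, so we may
take $U$ in $SO(N)$ or $SU(N)$. There the logarithmic Sobolev inequality gives
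$\|f-\E f\|_{L^d}\leq C\sqrt{d/N}\,\|\nabla f\|_{L^d}$, see \cite{Me,AS}.
Hence $\|S_k-\E S_k\|_{L^d}\leq Cd^CN^{-1/2}$.

So, after centring $S_2$ and $S_4$, every $S_k$ has norm at most
$(Cd^CN^{-1/11})^k$. The part of degree $d$ of $\log M$ is
\[
\sum_r\frac1{r!}\sum_{d_1+\dots+d_r=d}k_r(S_{d_1},\dots,S_{d_r}).
\]
By H\"older's inequality and the moment-cumulant relation this is at most
$(Cd^CN^{-1/11})^d$, apart from the terms $\E S_2$ and $\E S_4$.

To compute these two terms we replace the entries of $\sqrt NU$ by independent
Gaussians, with an error $O(1/N)$. For independent standard Gaussian vectors
$g$ and $g'$ we have
\begin{align*}
\E(g^*Bg)^2&=(\Tr B)^2+\tfrac2\beta\Tr B^2,\\
\E\,(g^*Bg')^2(g'^*Bg)^2
&=\big(1+\tfrac2\beta\big)\big((\Tr B^2)^2+\tfrac2\beta\Tr B^4\big).
\end{align*}
When $\beta=2$ the other off-diagonal terms of $S_4$ have mean zero, by
invariance under phases. Thus $\E S_2+\E S_4=\sum c_\mu^0t_\mu+O(1/N)$.

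We have shown that
$|\sum_{|\mu|=d}(c_\mu-c^0_\mu)\prod_i\Tr B^{\mu_i}|\leq N^{-d/12}$ for all
such $B$. If $\pi$ is a permutation of cycle type $\mu$, then the monomial
$\prod_aB_{a,\pi(a)}$ occurs only in the term indexed by $\mu$, and with a
positive integer coefficient. Cauchy's estimate finishes the proof.
\end{proof}

\section{Matrices with a Gaussian component}\label{sec:divisible}

Let $T_rF(W)=\E_GF(rW+\sqrt{1-r^2}\,G)$. This operator is self-adjoint and
multiplies Hermite polynomials of degree $d$ by $r^d$. By \eqref{eq:wick},
$\wick M$ is formally the density of $UWU^*$ with respect to $\gamma$. This
series can diverge rapidly, so we first resum it.

\begin{lemma}\label{lemma:density}
Given $D$ there are $K$ and $\kappa$, depending only on $D$, with the
following property. If the entries of $W$ are bounded by $N^{1/200}$, then
there is an invariant function $\Lambda$ such that
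\begin{enumerate}
\item $\E P(W)=\gamma(\Lambda P)$ for all $P\in\cP$;
\item $\|\Lambda\|_q\leq N$, for some $q\in(1,2)$ which depends only on upper
bounds for $\sigma^2$ and $k_4$;
\item for $0\leq r\leq1$, $T_r\Lambda$ is within $N^{-D}$ in $L^1(\gamma)$ of
a function of $\zeta_1,\dots,\zeta_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M'\in\cP$ be the truncation of
\[
\exp\Big(-\frac\beta4t_1^2-\frac\beta8t_2^2+\frac{2a_2}\beta t_4\Big)
\exp\Big(\sum_\mu(c_\mu-c_\mu^0)t_\mu\Big).
\]
The truncations of $e^{-\beta t_1^2/4}$ and $e^{-\beta t_2^2/8}$ have squared
norm at most $\sum_{j\leq J/2}4^{-j}\binom{2j}j\leq J$. That of
$e^{2a_2t_4/\beta}$ has bounded norm. By Theorem \ref{thm:cumulants},
multiplication by $\sum_{|\mu|=d}(c_\mu-c_\mu^0)t_\mu$ has norm at most
$2^d(2J)^{d/2}N^{-d/12}\leq N^{-d/20}$. Hence $\|M'\|_*\leq CJ$, and $M'$ is
within $CJN^{-K_0/20}$ of a polynomial in $t_1,\dots,t_{K_0}$.

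Since $\sigma^2\geq0$ and $\E|x_{12}|^4\geq1$, the numbers $2a_1+\beta/2$ and
$2a_2+\beta/4$ are non-negative. Let $u_1$ and $u_2$ be independent Gaussians
with these variances, and with means $0$ and $2a_1/\beta$. Then, up to degree
$J$,
\begin{equation}\label{eq:mixture}
M=M'\,\E_u\,e^{u_1t_1+u_2t_2}.
\end{equation}
We replace the law of each $u_i$ by its Gauss quadrature with $J$ nodes. This
preserves \eqref{eq:mixture}, and now $|u|\leq C\sqrt J$. Quadrature does not
increase even central moments, so $\E\, e^{c|u|^2}\leq C$ for some $c>0$.

Let $\gamma_u$ be the law of
$\frac{2u_1}{\beta\sqrt N}1+\sqrt v\,G$, where $v=1+\frac{4u_2}{\beta N}$. Let
$h_u$ be the function which takes the value $\wick{M'(\cdot/\sqrt v)}(G)$ at
this matrix. By \eqref{eq:wick} the Laplace transform of $h_u\gamma_u$ is
$M'(A)\exp(u_1t_1+u_2t_2+|A|^2/2)$. So
\[
\Lambda=\E_u\big(h_u\,d\gamma_u/d\gamma\big)
\]
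satisfies $(i)$.

We have $v^{\pm J}\leq2$, so $\|h_u\|_{L^2(\gamma_u)}\leq CJ$ by Lemma
\ref{lemma:norm}. A Gaussian integral gives
$\gamma_u((d\gamma_u/d\gamma)^a)\leq e^{Ca|u|^2}$ for $0<a\leq1$. H\"older's
inequality with $a=2(q-1)/(2-q)$ now gives
$\|\Lambda\|_q\leq CJ\,\E\, e^{Ca|u|^2}$. This proves $(ii)$ for $q$ close to
$1$.

Finally, $T_r\Lambda$ is a mixture of the same form, with $M'(r\,\cdot)$ and
$(ru_1,r^2u_2)$ in place of $M'$ and $u$. The density $d\gamma_u/d\gamma$ is a
function of $\zeta_1$ and $\zeta_2$. Scaling a matrix and adding a scalar
preserve the class of functions of $\zeta_1,\dots,\zeta_K$. So $(iii)$ follows
by applying Lemma \ref{lemma:few} in $L^2(\gamma_u)$, with $D+2$ in place of
$D$ and $K_0\geq20(D+2)$.
\end{proof}

From now on $D$ is fixed and $K\geq D+2$ is given by this lemma. We write
$\zeta=(\zeta_1,\dots,\zeta_K)$, and $F_K$ for the conditional expectation of
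$F$ given $\zeta$ under $\gamma$.

\begin{proposition}\label{prop:divisible}
There are $\delta\in(0,1/2)$ and $p<\infty$ such that the following holds. Let
$W$ be a Wigner matrix, $N^{-\delta}\leq s\leq1/4$, and
$V=\sqrt{1-s}\,W+\sqrt s\,G$. For every invariant $F$ with $|F|\leq1$,
\begin{enumerate}
\item $|\E F(V)|\leq N\|F\|_p+O(N^{-\infty})$;
\item $\E F(V)=\E F_K(V)+O(N^{-D})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r=\sqrt{1-s}$, so that $\E F(V)=\E\, T_rF(W)$. Truncate the entries at
$N^{1/300}$ and restore their means and covariances. With overwhelming
probability this moves $W$ by $O(N^{-\infty})$, and $T_rF$ is
$s^{-1/2}$-Lipschitz. So we may assume that Lemma \ref{lemma:density} applies.
Let $p=2q/(q-1)$. Both claims follow from that lemma once we show that
\begin{equation}\label{eq:transfer}
\E\, T_rF(W)=\gamma(\Lambda\,T_rF)+O(N^{-\infty}).
\end{equation}

By \cite{Ep} there is an $\alpha=\alpha(p)\geq1$ such that $z\mapsto T_z$ is a
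holomorphic family of contractions of $L^p(\gamma)$ on the lens
\[
\Omega=\Big\{z:\Big|\arg\frac{1+z}{1-z}\Big|<\frac\pi{2\alpha}\Big\}.
\]
This lens is mapped conformally onto the unit disc by
\[
w(z)=\frac{(1+z)^\alpha-(1-z)^\alpha}{(1+z)^\alpha+(1-z)^\alpha}.
\]
Thus $T_zF=\sum_jw(z)^jP_j$ with $\|P_j\|_p\leq1$. Since $w(0)=0$, $P_j$ is an
invariant polynomial of degree at most $j$. Put $r_1=\sqrt r$ and
$\delta=\kappa/(4\alpha)$. Then $1-w(r_1)\geq(s/8)^\alpha\geq cN^{-\kappa/4}$.
Cutting the series at $J/2$ gives
\[
T_{r_1}F=P+Q,\qquad\deg P\leq J/2,\qquad\|Q\|_p\leq e^{-N^{\kappa/2}}.
\]

We show that $T_{r_1}Q$ is small at every point of the set
$\cG=\{N|\lambda-\bar\lambda|^2\leq N^{\kappa/8}\}$. Shifting the Gaussian and
using the Cauchy--Schwarz inequality gives, for any $W_1,W_2\in\cH$,
\[
|T_{r_1}Q(W_1)|^2\leq T_{r_1}(Q^2)(W_2)\,
\exp\big(|W_1-W_2|^2/(1-r_1^2)\big).
\]
By invariance we may take both matrices diagonal with ordered entries. If both
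lie in $\cG$, the exponent is then at most $CN^{3\kappa/8}$. We integrate over
$W_2\in\cG$ with respect to $\gamma$, and use $\gamma(\cG)\geq1/2$. This gives
$T_{r_1}Q=O(N^{-\infty})$ on $\cG$.

Let $P'=T_{r_1}P=T_rF-T_{r_1}Q$. Since $P'^2\in\cP$, we have
\[
\E P'(W)^2\leq\|\Lambda\|_q\|P'\|_p^2\leq4N.
\]
Also $W\in\cG$ with overwhelming probability. Therefore, up to
$O(N^{-\infty})$,
\[
\E\, T_rF(W)=\E P'(W)=\gamma(\Lambda P')=\gamma(\Lambda\,T_rF).\qedhere
\]
\end{proof}

\section{The conditioned Gaussian ensemble}\label{sec:conditioned}

The law of $\zeta(W)$ may be singular. For random signs it lies on a lattice
and $\zeta_2$ is constant. So we need pointwise information about conditional
expectations under $\gamma$. We get it by moving eigenvalues which are far
from $\lambda_I$, using the change of variables of Johansson \cite{Jo}.

\begin{proposition}\label{prop:smooth}
Fix $k$ and $0<b<1/10$, and put $h=N^b$. Let $F$ be a Borel function of
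$\lambda_I$ with values in $[0,1]$, where $|I|=k$. There is a smooth function
$g:\bR^K\to[0,1]$, supported in $\{|y|\leq3\sqrt h\}$ and satisfying
$|\partial^\alpha g|\leq C_\alpha h^{|\alpha|}$, such that
\begin{enumerate}
\item $\gamma\big(F\bigm||\zeta-y|_\infty\leq N^{-K}\big)=g(y)+O(N^{1-K})$ for
$|y|\leq\sqrt h$;
\item $\|F_K-g(\zeta)\|_1=O(N^{-\infty})$.
\end{enumerate}
\end{proposition}

\begin{proof}
From a finite list depending only on $k$, choose an interval in $(-1,1)$ at
distance at least $c$ from all $\bar\lambda_i$ with $i\in I$. Choose smooth
functions $\psi_1,\dots,\psi_K$ supported in it, with
$\int jx^{j-1}\psi_l\,\rho_{sc}=\delta_{jl}$. For $|\theta|\leq C_1h$, the map
$\Gamma_\theta(x)=x+\theta\cdot\psi(x)/N$ is an increasing diffeomorphism. We
apply it to each eigenvalue and put
\[
\varrho_\theta(\lambda)=\frac{p_N(\Gamma_\theta\lambda)}{p_N(\lambda)}
\prod_i\Gamma_\theta'(\lambda_i).
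\]

Let $\cG=\{\sqrt N|\lambda-\bar\lambda|\leq h\}$. On $\cG$ we have
$\sum_i|\lambda_i-\bar\lambda_i|\leq h$ and
$F(\Gamma_\theta\lambda)=F(\lambda)$. The derivatives of $\log\varrho_\theta$
in $\theta$ of order at least $2$ are $O(1)$. Its gradient at $\theta=0$ is
\[
\frac\beta{2N}\sum_{i\neq j}
\frac{\psi(\lambda_i)-\psi(\lambda_j)}{\lambda_i-\lambda_j}
-\frac\beta2\sum_i\lambda_i\psi(\lambda_i)+O(1).
\]
This is $O(h)$ on $\cG$, because
$\iint\frac{\psi(x)-\psi(y)}{x-y}\rho_{sc}(x)\rho_{sc}(y)
=\int x\psi\rho_{sc}$.

On $\cG$ the map $\theta\mapsto\zeta(\Gamma_\theta\lambda)$ has value $O(h)$
at $0$, Jacobian matrix $1+o(1)$, and bounded higher derivatives. So if $C_1$
is large and $|y|\leq3\sqrt h$, the equation $\zeta(\Gamma_\theta\lambda)=y$
has a unique solution $\theta_*(\lambda,y)$, in the interior of the ball
$|\theta|\leq C_1h$. Its derivatives in $y$ are bounded.

Let $\phi$ be the standard Gaussian density conditioned on this ball. For
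every Borel set $Q\subseteq\bR^K$, a change of variables gives
\[
\gamma(F\,1_Q(\zeta))=\int\phi(\theta)\,\gamma\big(F(\Gamma_\theta\lambda)\,
1_Q(\zeta(\Gamma_\theta\lambda))\,\varrho_\theta(\lambda)\big)\,d\theta.
\]
The contribution of $\lambda\notin\cG$ is at most
\[
\int\phi(\theta)\,\gamma(\Gamma_\theta^{-1}\lambda\notin\cG)\,d\theta
\leq\int_{|\theta|>ch}\phi
+\gamma\big(\sqrt N|\lambda-\bar\lambda|>h/2\big)\leq Ce^{-ch^2}.
\]
Here we used Gaussian concentration: $\sqrt N|\lambda-\bar\lambda|$ is a
$C$-Lipschitz function of $G$, and its median is $o(h)$. Hence, up to
$Ce^{-ch^2}$ in total variation, the measure $Q\mapsto\gamma(F1_Q(\zeta))$ has
on $\{|y|\leq3\sqrt h\}$ the density
\[
p_F(y)=\gamma\big(1_\cG F\,w(\cdot,y)\big),\qquad
w(\lambda,y)=\frac{\phi(\theta)\varrho_\theta(\lambda)}
{\det\partial_\theta\zeta(\Gamma_\theta\lambda)}\bigg|_{\theta=\theta_*}.
\]

All derivatives of $\log w$ in $y$ are $O(h)$, so
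$|\partial^\alpha p_F|\leq C_\alpha h^{|\alpha|}p_1$. By Theorem
\ref{thm:local}, $|\zeta|\leq\sqrt h$ with overwhelming probability, so
$p_1\geq N^{-K}$ at some point. Since $\nabla\log p_1=O(h)$, it follows that
$p_1\geq\exp(-Ch^{3/2})$ on the whole ball. This is much larger than the error
$e^{-ch^2}$. So we may take $g=p_F/p_1$, multiplied by a cutoff equal to $1$
on $\{|y|\leq2\sqrt h\}$.
\end{proof}

\section{Removing the Gaussian component}\label{sec:removing}

\subsection{Extrapolation}
Let $0\leq s\leq1/4$. Independently for each entry, with probability
$(1-s)^{-3/2}-1$, multiply the entry of $W$ by an independent variable which
equals $2$ with probability $1/4$ and $0$ otherwise. Call the result
$\widetilde W_s$, and put
\[
W_s=\sqrt{1-s}\,\widetilde W_s+\sqrt s\,G.
\]
The multiplication preserves second moments and doubles third moments. So
$\widetilde W_s$ and $W_s$ are Wigner matrices, $W_0=W$, and the moments of
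order at most $3$ of an off-diagonal entry of $W_s$ do not depend on $s$.

Let $\delta$ be given by Proposition \ref{prop:divisible} for the family
$\widetilde W_s$. We put $b=\delta/9$, $\tau=N^{-\delta}$, and
\[
\cR_n\Phi=\sum_{j=0}^n(-1)^j\binom nj\E\,\Phi(W_{j\tau}).
\]
When $\cR_n\Phi$ is small, $\E\,\Phi(W)$ is close to a fixed linear
combination of expectations to which Proposition \ref{prop:divisible} applies.
The objective of this section is the following.

\begin{theorem}\label{thm:extrapolation}
Let $F=(\varphi1_B)(\lambda_I)$ be as in Theorem \ref{thm:main}. For every
large enough fixed $n$ we have $\cR_nF=O(N^{-D})$, uniformly in $I$, $\varphi$
and $B$.
\end{theorem}

Let $\eps>0$ be small. In this section $C_0$ denotes constants in exponents
which do not depend on $\eps$, nor on the integer $L$ introduced below. We
call a matrix \textit{regular} if $\|X\|\leq3$ and Theorem \ref{thm:local}
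$(ii)$ holds with $2\Psi$ in place of $\Psi$. By the resolvent expansion, with
overwhelming probability a Wigner matrix stays regular under all changes of
size $O(N^\eps)$ to a bounded number of entries.

\begin{lemma}\label{lemma:low}
Let $\Phi$ be a smooth function on $\cH$ with $|\Phi|\leq1$. Suppose that its
partial derivatives of each order $r$ in the entries are at most $N^{C_r}$
everywhere, and at most $C_rN^{-r(1/2-2b)}$ at regular matrices. Then
$\cR_n\Phi=O(N^{-bn})$.
\end{lemma}

\begin{proof}
Let $\nu_s$ be the law of one entry of $W_s$ and let $j\geq1$. By the heat
equation, $\partial_s^j\nu_s(f)$ is a combination of expectations of
derivatives of $f$ of order at most $2j$, with weights that have all moments
bounded. For an off-diagonal entry it vanishes on polynomials of degree at
most $3$, and for a diagonal entry on those of degree at most $1$. So by
Taylor's formula it is controlled by derivatives of $f$ of order at least $4$,
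respectively $2$.

By Leibniz' rule, $\partial_s^n\E\,\Phi(W_s)$ is a sum of terms in which at
most $n$ entries are treated in this way. Values of these entries larger than
$N^\eps$, and matrices which are not regular, contribute $O(N^{-\infty})$.
Otherwise an off-diagonal entry gives a factor $N^{-2+8b}$ and can be chosen
in at most $N^2$ ways. A diagonal entry gives $N^{-1+4b}$ and can be chosen in
$N$ ways. Hence the derivative is $O(N^{8bn})$, and
$\cR_n\Phi=O(\tau^nN^{8bn})$.
\end{proof}

\subsection{Patterns and effective matrices}
An eigenvalue is not a smooth function of the matrix near a collision. We
therefore group nearby eigenvalues and replace each group by a small matrix.

Consider the grid in $\{|y|\leq2+N^{-2/3+\eps}\}$ in which the point after $y$
is $y+N^{-\eps}\Delta(y)$. Over a bounded number of steps $\Delta$ changes by
a factor $1+o(1)$. Suppose that $W$ is regular, $y$ is a grid point,
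$|z-y|\leq\Delta(y)$, and $z$ is at distance at least
$\frac12N^{-3\eps}\Delta(y)$ from the spectrum. Then
\begin{equation}\label{eq:entries}
\|R(z)-m_{sc}(z_0)1\|_{\max}\leq CN^{5\eps}\Psi(y),\qquad
z_0=y+iN^\eps\Delta(y).
\end{equation}
Indeed $|\lambda_a-z_0|\leq CN^{4\eps}|\lambda_a-z|$ for all $a$. So by the
spectral theorem the entries of $R(z)-R(z_0)$ are at most
$CN^{4\eps}\max_i\mathrm{Im}\,R_{ii}(z_0)$.

Fix a smooth $\chi:\bR\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on
$[1/4,\infty)$. We put
\begin{gather*}
\cN(y,\eta)=\sum_a\frac{\eta^2}{(\lambda_a-y)^2+\eta^2}
=\frac\eta{2i}\Tr\big(R(y+i\eta)-R(y-i\eta)\big),\\
\cN_y=\cN(y,N^{-3\eps}\Delta(y)),\qquad\theta_y=\chi(\cN_y).
\end{gather*}
If $\eta\leq d\leq\eta'$, the eigenvalues at distance at least $d$ from $y$
contribute at most
\begin{equation}\label{eq:far}
2(\eta/d)^2\,\cN(y,\eta')
\end{equation}
to $\cN(y,\eta)$. For a regular matrix
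$\cN(y,N^\eps\Delta(y))\leq CN^{3\eps/2}$. So for such a matrix $\theta_y=1$
if no eigenvalue is within $\frac13N^{-\eps}\Delta(y)$ of $y$. On the other
hand, an eigenvalue within $N^{-3\eps}\Delta(y)$ of $y$ forces $\cN_y\geq1/2$.

\begin{definition}
Fix $I$ and an integer $L$. Given the matrix, declare each grid point $y$ to
be a \textit{cut}, independently and with probability $\theta_y$. The
\textit{cells} are the intervals between consecutive cuts which contain some
$\lambda_i$ with $i\in I$. The \textit{pattern} consists of the cells,
together with the number of eigenvalues above each of their endpoints. A
pattern is \textit{small} if each cell has at most $L$ interior grid points
and at most $L$ eigenvalues.
\end{definition}

There are at most $N^C$ small patterns. The probability $\Theta(W)$ of a given
pattern is the product of $\theta_y$ over the endpoints, of $1-\theta_y$ over
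the interior grid points, and of the indicator that the counts are correct.
The counts are locally constant on the support of the first product, so
$\Theta$ is smooth.

Fix a small pattern. Let $y_j$ be the left endpoint of its $j^{th}$ cell, and
put $\Delta_j=\Delta(y_j)$ and $\Psi_j=\Psi(y_j)$. The \textit{test points} of
this cell are the points of the circle which has the cell as a diameter, and
the points $y\pm iN^{-3\eps}\Delta(y)$ for the grid points $y$ of the cell.

Let $W^\circ$ be a regular matrix with no eigenvalue within
$N^{-3\eps}\Delta(y)$ of any endpoint $y$. For $Z$ in the complexification of
$\cH$, let $R^Z$ be the resolvent of $(W^\circ+Z)/\sqrt N$. We call $Z$
\textit{admissible} if $\|R^Z-R^0\|_{\max}\leq2\Psi_j$ at the test points of
each cell. Let the columns of $U_j$ be orthonormal eigenvectors of $W^\circ$
belonging to the $j^{th}$ cell. Integrating over its circle, we put
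\begin{gather*}
Q_j^{(l)}=-\frac1{2\pi i}\oint(z-y_j)^l\,U_j^*R^Z(z)U_j\,dz,\\
H_j(Z)=N\big(Q_j^{(0)}\big)^{-1/2}Q_j^{(1)}\big(Q_j^{(0)}\big)^{-1/2}.
\end{gather*}
This is the usual reduction of perturbation theory \cite{Ka}.

For admissible $Z$ we have $\|R^Z-R^0\|\leq2N\Psi_j$, and the circle has
length $O(N^{-\eps}\Delta_j)$. So the spectral projection changes by
$O(N^{-\eps})$, and the same is true of each $\cN_y$. In particular $H_j$ is
holomorphic near $Z$, and $\|H_j\|\leq N\Delta_j$. If $Z$ is self-adjoint, the
eigenvalues of $H_j(Z)$ are the numbers $N(\lambda_a-y_j)$, where
$\lambda_a=\lambda_a(W^\circ+Z)$ lies in the cell.

\begin{lemma}\label{lemma:derivatives}
Let $e_1,\dots,e_r$ be positions of entries, regarded as edges on
$\{1,\dots,N\}$. Suppose that they form $l$ connected components. At every
admissible $Z$, the derivative $\partial_{e_1}\cdots\partial_{e_r}$ of
$\Psi_jH_j$, and of $\cN_y$ for $y$ in the $j^{th}$ cell, is
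\[
O\big(\Psi_j^{\,l}\,N^{-r(1/2-C_0\eps)}\big),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
The derivative of $R^Z$ is $N^{-r/2}$ times a bounded sum of matrices of rank
one. Each is the product of a column of $R^Z$, of $r-1$ entries of $R^Z$, and
of a row of $R^Z$. At least $l-1$ of these entries are off the diagonal. By
\eqref{eq:entries} the row and the column have length at most
$CN^{5\eps}\sqrt N\Psi_j$. So the derivative has trace norm
$O(N\Psi_j^{l+1}N^{-r(1/2-C_0\eps)})$. Multiplying by $\Delta_j$ gives the
claim for $\cN_y$, $Q_j^{(0)}$ and $Q_j^{(1)}/\Delta_j$. The chain rule gives
it for $\Psi_jH_j$, because splitting the edges into groups does not decrease
the total number of components.
\end{proof}

Let $\Xi=(\Xi_j)_j$ be self-adjoint matrices whose sizes are the numbers of
eigenvalues in the cells. We define
\[
\Phi_\Xi(W)=\Theta(W)\int
\exp\Big(i\sum_j\langle\Xi_j,O_jH_jO_j^*\rangle\Big)\,dO,
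\]
where the $O_j$ are Haar distributed and $H_j$ is any self-adjoint matrix with
the eigenvalues $N(\lambda_a(W)-y_j)$ of the $j^{th}$ cell. Locally we may use
the formula above for $H_j$. So $\Phi_\Xi$ is smooth, and each of its
derivatives is polynomially bounded. If $|\Xi|\leq N^b$ and $\eps$ is small,
then Lemma \ref{lemma:derivatives} at $Z=0$ shows that Lemma \ref{lemma:low}
applies to $\Phi_\Xi$.

\subsection{High frequencies}

\begin{lemma}\label{lemma:high}
Let $A'\geq1$, and let $\eps$ be small in terms of $b$ and $A'$. For every $L$
and every Wigner matrix $W$ we have $\E\,\Phi_\Xi(W)=O(N^{-\infty})$,
uniformly over small patterns and $N^b\leq|\Xi|\leq N^{A'}$.
\end{lemma}

\begin{proof}
Let $\xi_m=\max_j|\Xi_j|\Psi_j^{m-1}$, and let $m\geq1$ be the least integer
with $\xi_m\leq N^{0.45m}$. Then $m\leq m_0=\lceil3A'\rceil$. Since
$\xi_m\geq N^{-1/3}\xi_{m-1}$ when $m\geq2$, we have $\xi_m\geq cN^b$ in all
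cases. Define $\rho$ by
\begin{equation}\label{eq:rho}
\xi_m\rho^m=N^{3m\eps}.
\end{equation}
With $c_0=b/(4m_0)$ we have $N^{-0.45}\leq\rho\leq N^{-3c_0}$. In this proof
$C_0$ may depend on $m_0$.

\medskip\noindent\textbf{Step 1. Resampling.}
Let $p=\rho^2/N$. Independently give each off-diagonal position each of the
colours $1,\dots,m$ with probability $p$, and otherwise no colour. Let $W^+$
and $W^-$ be independent copies of $W$, and let the $\omega_e$ be independent
signs. Replace each coloured entry $W_e$ by $W^{\omega_e}_e$. The result $W'$
has the law of $W$.

Write $W'=W^\circ+Y$ with $W^\circ=\E(W'\mid W)$. The matrix $W^\circ/(1-mp)$
is a Wigner matrix, and $mp=o(1/N)$. So we may condition on $W$ and assume
that $W^\circ$ is regular, satisfies Theorem \ref{thm:local} $(i)$ with
$\eps/4$, and has entries at most $N^\eps$. We also fix the $O_j$ and absorb
them into $\Xi$.

The entries of $Y$ are now independent and centred, with
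$\E|Y_e|^r\leq C_rpN^{r\eps}$. Consider a form of fixed degree $r$ in these
entries, with coefficients at most $1$. In any of its moments each position
must occur at least twice, and $N^2p=N\rho^2\geq1$. So with overwhelming
probability the form is at most $N^\eps(N^{\eps}\sqrt N\rho)^r$. Bounding row
sums gives also $\|Y\|\leq N^{3\eps}$ with overwhelming probability.

Let $z$ be a test point at which \eqref{eq:entries} applies, and let
$B_r=N^{-r/2}(R^0Y)^rR^0$. We substitute \eqref{eq:entries} for each factor
$R^0$. The term in which every factor is scalar has norm at most
$N^{-r(1/2-3\eps)}\leq\Psi_jN^{-r(1/6-3\eps)}$. By the bound on forms, the
other terms have entries $O(\Psi_j(N^{12\eps}\rho)^r)$. So for any fixed
$r_0$, with overwhelming probability,
\[
\|B_r\|_{\max}\leq\Psi_jN^{-2c_0r}\qquad(1\leq r\leq r_0).
\]
A net makes this uniform in $z$. It gives
$\|N^{-r_0/2}(R^0Y)^{r_0}\|\leq CN^{1-2c_0r_0}$. Taking $r_0\geq6/c_0$, we get
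$\|B_r\|_{\max}\leq\Psi_jN^{-3c_0r/2}$ for all $r\geq1$. Hence
\begin{equation}\label{eq:good}
\|R^{sY}-R^0\|_{\max}\leq\Psi_j\qquad\text{for complex }|s|\leq N^{c_0}.
\end{equation}
We call this the \textit{good} event.

If $W^\circ$ has an eigenvalue within $N^{-3\eps}\Delta(y)$ of an endpoint
$y$, then on the good event $\cN_y(W')\geq1/4$, and so $\Theta(W')=0$.
Otherwise \eqref{eq:good} holds at all test points. The counts are then the
same for $W^\circ$ and $W'$, and we may assume that they are those of the
pattern. On the good event $sY$ is admissible for $|s|\leq N^{c_0}$. By the
resolvent expansion it stays admissible when $m$ entries of $Y$ are changed by
$O(N^\eps)$.

\medskip\noindent\textbf{Step 2. Reduction to a phase of degree $m$.}
Let $f(Z)=\sum_j\langle\Xi_j,H_j(Z)\rangle$, and let $f_r$ be its Taylor term
of degree $r$ at $0$. Fix $D'$. By Cauchy's estimate in $s$, on the good event
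$f(Y)$ and $\Theta(W')$ are within $N^{-D'}$ of their Taylor polynomials of
some bounded degree $r_1$. Put $\psi=\sum_{m<r\leq r_1}f_r(Y)$.

Call a coloured edge \textit{isolated} if it meets no other coloured edge.
Expose the coloured edges one by one. Each meets an earlier one with
probability $O(\rho^2)$. So with overwhelming probability each colour has
between $N\rho^2/4$ and $N\rho^2$ isolated edges.

We condition on everything except the signs $\omega_e$ of the isolated edges.
We may assume that the entries of $W^\pm$ are at most $N^\eps$, and that the
good event still has overwhelming probability. Now $\psi$ is a multilinear
polynomial in the signs. We write $\psi=\psi_{<m}+\psi_{\geq m}$ according to
the degree in the signs.

Let $S$ be a set of $m$ isolated edges. By Lemma \ref{lemma:derivatives} with
$l=m$, on the good event $(\partial_Sf)(sY)=O(\xi_mN^{-m/2+C_0\eps})$ for
$|s|\leq N^{c_0}$. This remains true when the entries in $S$ are changed by
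$O(N^\eps)$. The coefficient of $s^{r-m}$ is $\partial_Sf_r(Y)$. So the mixed
difference $D_S\psi$ in the signs of $S$ is $O(\xi_mN^{-m/2-c_0+C_0\eps})$. By
Parseval's identity and \eqref{eq:rho},
\[
\E_\omega|\psi_{\geq m}|^2\leq\sum_S\E_\omega|D_S\psi|^2
\leq C(N\rho^2)^m\xi_m^2N^{-m-2c_0+C_0\eps}\leq N^{-c_0}.
\]
By Bonami's inequality every fixed $L^r$ norm of $\psi_{\geq m}$ is
$O(N^{-c_0/2})$. So we may replace $e^{i\psi_{\geq m}}$ by a Taylor
polynomial. We obtain
\[
\E_\omega\big(\Theta(W')e^{if(Y)}\big)
=\E_\omega\big(\Pi\,e^{i(f_0+\dots+f_m+\psi_{<m})}\big)+O(N^{-D'}),
\]
where $\Pi$ is a polynomial in the signs, of bounded degree and with
polynomially bounded coefficients.

Take a monomial of $\Pi$. Let $S_0$ be its set of edges, and freeze their
signs. We apply the Cauchy--Schwarz inequality once for each colour. The
$m$-fold difference kills $f_0,\dots,f_{m-1}$ and $\psi_{<m}$. So the
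expectation of this monomial times the exponential has modulus at most
\[
\big(\E_{\omega,\omega'}\exp(i\cT(V_1,\dots,V_m))\big)^{2^{-m}},
\qquad\cT=\nabla^mf(0).
\]
Here $\omega'$ is an independent copy of $\omega$. The matrix $V_s\in\cH$ has
the entries $W_e^{\omega_e}-W_e^{\omega'_e}$ on the isolated edges of colour
$s$ outside $S_0$, and is zero elsewhere. There are polynomially many possible
sets $S_0$. So by Jensen's inequality it remains to prove, for each
deterministic $S_0$ of bounded size, that
\begin{equation}\label{eq:goal}
\E\exp(i\cT(V_1,\dots,V_m))=O(N^{-\infty}).
\end{equation}
Here we condition only on $W$ and on the number of isolated edges of each
colour. Then $\cT$ is deterministic, and by symmetry the isolated edges form a
uniformly random coloured matching.

\medskip\noindent\textbf{Step 3. Passing to Gaussian arguments.}
Let $\cT^\circ$ be obtained from $\cT$ by keeping only the coefficients for
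which the $m$ edges cover $2m$ distinct vertices. This does not change
\eqref{eq:goal}. The coefficients of $\cT^\circ$ are
$O(\xi_mN^{-m/2+C_0\eps})$. Let $G_1,\dots,G_m$ be independent copies of
$\sqrt{c_1p}\,G$, with $c_1$ small. We replace $V_s$ by $G_s$ for
$s=1,\dots,m$ in turn.

Condition on the other arguments and write
\[
\cT^\circ(G_1,\dots,G_{s-1},V_s,\dots,V_m)=\langle v,V_s\rangle.
\]
Given its support, each of the other arguments has independent centred
entries, of total variance $O(N\rho^2)$. So by a moment bound and
\eqref{eq:rho}, with overwhelming probability
\[
\max_e|v_e|^2\leq v_0^2,\qquad v_0^2=N^{C_0\eps}/(N\rho^2)=o(1).
\]
An edge $e\notin S_0$ of colour $s$ contributes the factor
$\frac12(1+|\hat\nu(v_e)|^2)\in[0,1-c|v_e|^2]$, where $\hat\nu$ is the
characteristic function of an entry.

Choose the edges of colour $s$ one at a time. Each is uniform on a set which
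omits only $O(N^2\rho^2)$ positions. So the conditional expectation of
$e^{i\langle v,V_s\rangle}$ is at most
\[
\big(1-c|v|^2/N^2+C\rho^2v_0^2\big)^{N\rho^2/4}
\leq Ce^{-c_1p|v|^2/2}=C\,\E_{G_s}e^{i\langle v,G_s\rangle},
\]
because $N\rho^4v_0^2\leq1$. Hence the left side of \eqref{eq:goal} is at most
$C\,\E\exp(i\cT^\circ(G_1,\dots,G_m))+O(N^{-\infty})$.

Next we restore $\cT$. A removed coefficient whose edges form $l$ components
covers at most $\min(m+l,2m-1)$ vertices. By Lemma \ref{lemma:derivatives} it
is $O(\xi_mN^{(m-l)/3-m/2+C_0\eps})$. Summing squares gives
\[
p^m\|\cT-\cT^\circ\|_{HS}^2\leq N^{-1/3+C_0\eps}.
\]
By Gaussian hypercontractivity,
$p|(\cT-\cT^\circ)(G_1,\dots,G_{m-1},\cdot)|^2\leq1$ with overwhelming
probability. We integrate over $G_m$ and use $|a|^2\geq|a'|^2/2-|a-a'|^2$. It
is then enough to bound $\E\exp(i\cT(G_1,\dots,G_m)/\sqrt2)$.

\medskip\noindent\textbf{Step 4. The Gaussian bound.}
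If $m=1$, then $\cT(Z)=\sqrt N\sum_j\langle\Xi_j,U_j^*ZU_j\rangle$. The
expectation is at most $\exp(-c\rho^2\xi_1^2)=\exp(-cN^{6\eps})$.

Let $m\geq2$. Integrating over one argument gives an expression of the form
$e^{-c|v|^2}$. So the expectation can only increase if we project each $G_s$
onto a subspace. Take a cell $j$ at which $\xi_m$ is attained, and a largest
entry $(a,a')$ of $\Xi_j$. Denote the eigenvalues and eigenvectors belonging
to $W^\circ$ by $\lambda_l$ and $u_l$. By rigidity there is a set
$\mathcal B$ of $\lceil N^\eps\rceil$ indices $l$ such that $\lambda_l$ lies
in no cell and $|\lambda_l-y_j|\leq N^{2\eps}\Delta_j$.

We project the first argument onto the span of the $u_au_l^*+u_lu_a^*$ with
$l\in\mathcal B$. We project the second onto the span of the
$\eta u_{a'}u_l^*+\bar\eta u_lu_{a'}^*$, where $|\eta|=1$, and all the others
onto the span of the $u_lu_l^*$. These directions do not affect the other
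cells. Perturb $W^\circ/\sqrt N$, in its eigenbasis, by entries $w_{al}$ and
$w_{a'l}$ and by diagonal entries $d_l$. The term of second order in $w$ of
$(H_j)_{aa'}$ is then
\[
\frac N2\sum_{l\in\mathcal B}w_{al}\bar w_{a'l}
\Big(\frac1{\lambda_a-\lambda_l-d_l}+\frac1{\lambda_{a'}-\lambda_l-d_l}\Big).
\]
The two denominators have the same sign, because $\lambda_l$ is outside the
cell. So the projected phase is
$\sum_{l\in\mathcal B}\alpha_l\,g_{1l}\cdots g_{ml}$, with independent standard
Gaussians $g_{sl}$. For a suitable $\eta$,
\[
|\alpha_l|\geq c\,p^{m/2}N^{1-m/2}|\Xi_j|(N^{2\eps}\Delta_j)^{1-m}
=c\,\xi_m\rho^mN^{-2(m-1)\eps}\geq1.
\]
The terms are independent, and each has characteristic function in $[0,1-c]$.
So the expectation is at most $(1-c)^{N^\eps}$, which proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extrapolation}]
Suppose first that $B=\bR^k$. Put $A'=A+D+1$, and fix $\eps$ small enough for
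all of the above.

We begin by choosing $L$. Let $\cN'_y=\cN(y,N^{-\eps/2}\Delta(y))$. We apply
\eqref{eq:far} and Theorem \ref{thm:local} with $\eps/4$. With overwhelming
probability, $\cN'_y$ exceeds the number of eigenvalues within
$N^{-\eps/4}\Delta(y)$ of $y$ by at most $1$. Let $\Phi=1-\chi(\cN'_y/L)$. By
Lemma \ref{lemma:gaussian} $(ii)$ and Proposition \ref{prop:divisible} $(i)$,
we can fix $L$ so that $\E\,\Phi(W_s)=O(N^{-D-2})$ for $\tau\leq s\leq1/4$.
The proof of Lemma \ref{lemma:derivatives} applies to $\cN_y'$ at any regular
matrix, so Lemma \ref{lemma:low} extends this bound to $s=0$.

Thus for each $W_{j\tau}$, outside an event of probability $O(N^{-D})$, the
conclusions of Theorem \ref{thm:local} hold and $\cN'_y\leq L/4$ at all grid
points. Then at most $L/2$ eigenvalues lie within $N^{-\eps/2}\Delta(y)$ of
any grid point $y$. So among any $L+1$ consecutive grid points there is one
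with $\theta_y=1$, and the pattern is necessarily small. Hence the sum of
$\Theta$ over the small patterns, which is always at most $1$, equals $1$
outside this event.

On the support of $\Theta$ we can write $F=f((H_j)_j)$. Here $f$ is bounded by
$1$, invariant under conjugation of each $H_j$, $CN^A$-Lipschitz by Weyl's
inequality, and supported in a ball of radius $CN$. Take a radial Schwartz
function of integral $1$ whose Fourier transform is supported in the unit
ball, and convolve $f$ with it at the scale $N^{-A'}$. This changes $f$ by
$O(N^{-D})$ uniformly. Therefore
\[
\cR_nF=\sum_{\text{small patterns}}\int_{|\Xi|\leq N^{A'}}
\cR_n\Phi_\Xi\;d\nu(\Xi)+O(N^{-D}),
\]
where the complex measures $\nu$ have total mass at most $N^C$, with $C$
independent of $n$. The integrand is $O(N^{-bn})$ for $|\Xi|\leq N^b$, by
Lemma \ref{lemma:low}. Otherwise it is $O(N^{-\infty})$, by Lemma
\ref{lemma:high} applied to each $W_{j\tau}$. This proves the claim for large
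$n$.

For a general convex $B$, choose Lipschitz functions
$\varphi^-\leq\varphi1_B\leq\varphi^+$ which agree outside the
$N^{-A_1}$-neighbourhood of the boundary of $B$. This neighbourhood has volume
$O(N^{-A_1})$ in $[-3,3]^k$. By Lemma \ref{lemma:gaussian} $(i)$ and
Proposition \ref{prop:divisible} $(i)$, for large $A_1$ it has probability
$O(N^{-D})$ under each $W_{j\tau}$ with $j\geq1$. The case already proved,
applied to $\varphi^+$ and $\varphi^-$, now bounds $\cR_nF$ from above and
below.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F=(\varphi1_B)(\lambda_I)$, and let $g$ be given by Proposition
\ref{prop:smooth}. For $1\leq j\leq n$ we have
\[
\E F(W_{j\tau})=\E F_K(W_{j\tau})+O(N^{-D})
=\E\, g(\zeta(W_{j\tau}))+O(N^{-D}).
\]
The first equality is Proposition \ref{prop:divisible} $(ii)$. The second is
part $(i)$ of that proposition, applied to $F_K-g(\zeta)$.

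When $\|X\|\leq3$, the derivatives of order $r$ of $\zeta$ in the entries are
$O(N^{-r/2})$. On the support of $g(\zeta)$ we have $\Tr(X^2)\leq2N$, so there
they are polynomially bounded. Thus Lemma \ref{lemma:low} applies to
$g(\zeta)$. Together with Theorem \ref{thm:extrapolation} it gives
$\cR_n(F-g(\zeta))=O(N^{-D})$ for large $n$. We have just bounded all the
terms of this sum with $j\geq1$. So the term with $j=0$ is also small, that is,
\[
\E F(W)=\E\, g(\zeta(W))+O(N^{-D}).
\]

By Theorem \ref{thm:local}, $|\zeta(W)|\leq\sqrt h$ with overwhelming
probability. So Proposition \ref{prop:smooth} $(i)$ gives
\begin{equation}\label{eq:last}
\E F(G^{[K]})=\E\, g(\zeta(W))+O(N^{-D}).
\end{equation}
The number $K$ came from Lemma \ref{lemma:density} and depends only on $D$.
Replacing $D$ by $D+1$ removes the implied constant.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:linear} and \ref{cor:matching}]
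A product of $l\leq r$ of the traces is a linear combination, with bounded
coefficients, of $O(N^l)$ functions to which Theorem \ref{thm:main} applies.
So its expectation is $O(N^l)$ and changes by $O(N^{l-D-r-1})$. The
moment-cumulant relation gives Corollary \ref{cor:linear}.

For Corollary \ref{cor:matching} take $D=n$. Equation \eqref{eq:last} holds
for every small $b>0$, with the same $g$ for both matrices. We exchange the
entries one at a time in $\E\, g(\zeta)$. The bound on $\|X\|$ in Theorem
\ref{thm:local} does not require identically distributed entries. So by
Taylor's formula each of the $O(N^2)$ exchanges costs $O(N^{-(n+1)(1/2-b)})$.
\end{proof}

\section{The gap distribution and the free cumulants}\label{sec:gaps}

Let $\cE$ be as in Theorem \ref{thm:gaps} and put
$s_a=\lambda_a-\lambda_{a+1}$. By rigidity we may assume that
$B_a\subseteq[0,N^{-1/2}]$, since this changes both sides by $O(N^{-\infty})$.

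\begin{lemma}\label{lemma:coefficients}
For $1\leq|\mu|\leq d\leq J$ we have
$|\gamma(1_\cE\wick{t_\mu})|\leq(Cd)^{4d}N^{-\ell(\mu)/4}$.
\end{lemma}

\begin{proof}
Put $\ell=\ell(\mu)$ and
\[
q_\mu(A)=\E\prod_jN^{-\mu_j/2}\Tr\big(A(A+G)^{\mu_j-1}\big).
\]
Let $\cD_\mu F(W)$ be the $\ell^{th}$ derivative of $F$ at $W$ in the
directions $\frac2\beta N^{-\mu_j/2}W^{\mu_j-1}$. Testing on exponentials and
using \eqref{eq:wick} shows that $\gamma(\cD_\mu F)=\gamma(F\wick{q_\mu})$. On
invariant functions,
\[
\cD_\mu=\Big(\frac2{\beta N}\Big)^\ell\sum_{i_1,\dots,i_\ell}
\prod_j\lambda_{i_j}^{\mu_j-1}\;\partial_{i_1}\cdots\partial_{i_\ell}.
\]
This is a combination of products of the vector fields
$\sum_i\lambda_i^j\partial_i$, which are tangent to the walls
$\lambda_i=\lambda_{i+1}$. So there are no boundary terms, and the identity
holds for smooth functions of the ordered eigenvalues with bounded
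derivatives.

We take $F$ to be a function of $(s_a)_{a\in I}$ with compact support in
$(0,\infty)^k$. We integrate by parts in the coordinates
$(s_1,\dots,s_{N-1},\lambda_N)$, and then let $F$ tend to $1_\cE$. This gives
\begin{multline*}
\gamma(1_\cE\wick{q_\mu})=\Big(\frac{-2}{\beta N}\Big)^\ell
\sum_{a_1,\dots,a_\ell\in I}\\
\int_\cE\partial_{s_{a_1}}\cdots\partial_{s_{a_\ell}}
\Big(p_N\prod_j\big(\lambda_{a_j}^{\mu_j-1}-\lambda_{a_j+1}^{\mu_j-1}\big)\Big).
\end{multline*}

The function being differentiated is entire in the $s_a$. We apply Cauchy's
formula on the circles of centre $s_a$ and radius $N^{-3/4}s_a$. A point of
such a circle is $s_a'e^{iw_a}$, with $s'_a/s_a=1+o(1)$ and
$w_a=O(N^{-3/4})$. By the triangle inequality, the phases $e^{iw_a}$ do not
increase any $|\lambda_i-\lambda_j|$. They change each
$\mathrm{Re}(\lambda_i^2)$ by
\[
O\Big(\sum_as_aw_a^2(1+\|X\|)\Big)=O\big(N^{-2}(1+\|X\|)\big).
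\]
So they increase $|p_N|$ by a factor of at most $e^{C(1+\|X\|)}$. The product
over $j$ is at most $d^\ell(C+C\|X\|)^d\prod_js_{a_j}$. We change variables
from $s_a$ to $s_a'$, and use $x^d\leq d!\,e^x$ and $\gamma(e^{C\|X\|})=O(1)$.
This gives
\[
|\gamma(1_\cE\wick{q_\mu})|\leq(Cd)^{3d}N^{-\ell/4}.
\]

It remains to pass from $q_\mu$ to $t_\mu$. By Wick's formula, $q_\mu-t_\mu$
is a sum over $j\geq1$ of at most $d^{2j}$ terms $N^et_\nu$ with
$|\nu|=|\mu|-2j$. Every connected component contains a letter $A$, so
\eqref{eq:genus} gives $e\leq-|\ell(\mu)-\ell(\nu)|$. Let $x_n$ be the maximum
of $N^{\ell(\mu)/4}|\gamma(1_\cE\wick{t_\mu})|$ over $|\mu|=n$. Then for
$n\leq d$,
\[
x_n\leq(Cd)^{3d}+\sum_{1\leq j<n/2}d^{2j}x_{n-2j}.
\]
By induction $x_n\leq2(2d)^n(Cd)^{3d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Suppose first that the entries are bounded by $N^{1/200}$. By Theorem
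\ref{thm:cumulants},
\[
\sum_{|\mu|\leq J}|c_\mu|N^{|\mu|/20-\ell(\mu)/4}\leq C.
\]
Exponentiating gives the same bound for the $m_\mu$. So for small $\kappa$,
Lemma \ref{lemma:coefficients} gives $|g_d|\leq N^{-d/30}$ for
$1\leq d\leq J$.

By Lemma \ref{lemma:density} $(i)$, the Hermite expansion of $\Lambda$ agrees
with $\wick M$ up to degree $J$. So the function
\[
z\mapsto\gamma(\Lambda\,T_z1_\cE)-\sum_{d\leq J}g_dz^d
\]
vanishes to order $J$ at $0$. It is holomorphic and bounded by $2N$ on
$\Omega$. By Schwarz's lemma it is at most $2N|w(z)|^J$, which is
$O(N^{-\infty})$ at $z=\sqrt{1-s}$ when $\tau\leq s\leq1/4$.

For fixed $d$, truncating the entries changes $g_d$ by $O(N^{-\infty})$. So
$g_d=O(N^{-d/30})$ for every Wigner matrix. Also
$g_d(W_s)=(1-s)^{d/2}g_d(\widetilde W_s)$. Hence \eqref{eq:transfer}, applied
to $\widetilde W_s$, gives
\[
\Prob(W_s\in\cE)=\sum_{d\leq30D}g_d(W_s)+O(N^{-D}),\qquad\tau\leq s\leq1/4.
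\]

The function $s\mapsto g_d(W_s)$ is a Laurent polynomial of bounded degree in
$\sqrt{1-s}$, and it is bounded on $[0,1/4]$. So its derivatives are bounded,
and its $n^{th}$ difference with step $\tau$ is $O(\tau^n)$. The event $\cE$
is a convex condition on at most $2k$ eigenvalues, so Theorem
\ref{thm:extrapolation} gives $\cR_n1_\cE=O(N^{-D})$. Therefore the last
formula also holds at $s=0$, as required.
\end{proof}

\end{document}
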